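\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),topsep=2pt,itemsep=0pt}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\title{Packing arbitrary families of trees in quasirandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a dense quasirandom graph with $n$ vertices and $rn$ edges decomposes into any family of trees that have at most $r$ edges each and $rn$ edges in total. The trees may differ, and their degrees are unrestricted. For large complete graphs this proves a conjecture of B\"ottcher, Hladk\'y, Piguet and Taraz.
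\end{abstract}

\section{Introduction}

Our subject is the following strengthening of Ringel's conjecture~\cite{Ri}, proposed by B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT}. A family of graphs \emph{packs} into $G$ if $G$ contains edge-disjoint copies of its members.

\medskip\noindent{\bf Conjecture.}
Every family of trees with at most $n$ edges each, and at most $\binom{2n+1}{2}$ edges in total, packs into $K_{2n+1}$.
\medskip

We prove this for large $n$ as a special case of a theorem on quasirandom graphs. A graph $G$ with $n$ vertices and density $p=e(G)/\binom n2$ is \emph{$(\xi,s)$-typical} if each set $S$ of at most $s$ vertices has $((1\pm\xi)p)^{|S|}n$ common neighbours.

\begin{theo}\label{main}
For every $p>0$ there are $\xi>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $G$ be a $(\xi,18)$-typical graph with $n$ vertices and density $p$. Then every family of trees with at most $p(n-1)/2$ edges each, and at most $e(G)$ edges in total, packs into $G$.
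\end{theo}

Keevash and Staden~\cite{KS} proved the case of $n$ copies of one tree, assuming typicality for sets of size $2^{50\cdot 8^3}$. Their theorem includes Ringel's conjecture for large $n$, which was proved independently by Montgomery, Pokrovskiy and Sudakov~\cite{MPS2}. Both proofs depend on the trees being isomorphic.

The bound on the size of the trees is asymptotically best possible for every $p$. Two stars with $(1/2+\eps)pn$ edges cannot share a centre if $\xi\ll\eps$. So a packing of such stars leaves linearly many vertices that are not centres, and misses all edges between them.

Earlier results on families of different trees restrict the degrees. Approximate packings were found in~\cite{BHPT} for bounded degrees, and by Ferber and Samotij~\cite{FS} and Allen, B\"ottcher, Hladk\'y and Piguet~\cite{ABHP} for degrees up to $cn/\log n$. Joos, Kim, K\"uhn and Osthus~\cite{JKKO} proved the conjecture for large $n$ and bounded degrees. The strongest previous result that we know is due to Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT}, building on~\cite{ABCT}. It gives perfect packings in quasirandom graphs when all degrees are at most $cn/\log n$. These authors also treat much larger trees, but they point out that beyond this degree bound their random embedding overloads some host vertices.

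Our proof borrows several ideas. The division into small stars, paths and large stars comes from~\cite{MPS1,KS}. From~\cite{KS} we take the placement of high degree vertices by perfect matchings, the random division of potential leaves among the star centres of a tree, and the use of the hypergraph matchings of~\cite{EGJ}. Our last step for small stars follows~\cite{ABCT,KS}. Anchoring paths at prescribed pairs of vertices is suggested by~\cite{KSO,ABCHPT}. The main new ingredients are a way to align different trees, a fractional decomposition that allows host vertices to carry unequal loads, an elementary absorber for paths that needs no design theory, and a treatment of the extremal families of stars.

\subsection{Notation}

The host graph $G$ has vertex set $V$ of size $n$, density $p$ and average degree $d=p(n-1)$. We write $N(S)$ for the common neighbourhood of $S$. The trees are $(T_w:w\in W)$, and $\phi_w$, or just $\phi$, is the partial embedding of $T_w$. A \emph{slot} is a pair $(w,y)\in W\times V$, and it is \emph{used} if $y$ is in the image of $\phi_w$. Trees are rooted, at a non-leaf if possible unless we say otherwise. A vertex $v$ has parent $v^-$ and $\ch(v)$ children. Its \emph{branch} consists of $v$ and its descendants.

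Throughout, $L=\exp((\log\log n)^2)$, so $L=n^{o(1)}$ and $L$ exceeds every power of $\log n$. An event holds \emph{whp} if it fails with probability $n^{-\omega(1)}$. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$. Constants chosen for one density also serve for all larger densities. We take $n$ large in terms of all constants and ignore rounding where it is harmless.

\section{Proof overview and tools}

A \emph{star edge} of a tree joins a leaf to a vertex of degree at least $n/L^3$. We split Theorem~\ref{main} into two statements. In both, $G$ is $(\xi,18)$-typical and the trees have exactly $e(G)$ edges in total.

\begin{theo}\label{flex}
Let $\xi\ll\eta,p$ with $\eta\le10^{-3}$. Suppose there are at most $3n$ trees, each has at most $(1/2+\eta^2)d$ edges, and at least $\eta nd$ edges are not star edges. Then the trees decompose $G$.
\end{theo}

\begin{theo}\label{stars}
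Let $\xi\ll\eta\ll p$. Suppose each tree has at most $d/2$ edges, any two have more than $d/2$ edges together, and at most $\eta nd$ edges are not star edges. Then the trees decompose $G$.
\end{theo}

To deduce Theorem~\ref{main}, add single edges until the total is $e(G)$. While two trees have at most $d/2$ edges together, glue them at a vertex. At most $2n$ trees remain, so one of the two theorems applies.

In both proofs each tree has a small \emph{core} containing its vertices of high degree. We group trees with similar cores and embed each group in a \emph{cell} of $V$, so that corresponding core vertices fill the cell bijectively. For Theorem~\ref{flex} we extend this to a fractional decomposition, round it to an approximate decomposition (Section~\ref{sec:approx}), and finish with reserved leaves or paths. For Theorem~\ref{stars} we first embed a few exceptional trees so that they cover all edges within a small set of vertices. Hall's theorem then distributes the remaining edges among the stars.

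\subsection{Preliminaries}

We use the Chernoff and bounded differences inequalities~\cite{McD}, and the following martingale bounds (see~\cite{Fr}). Let $X_i\in[0,M]$ be adapted, with conditional means $E_i$ satisfying $\sum E_i\le\mu$. Then
\begin{equation}\label{conc}
\Pb\Big(\Big|\sum(X_i-E_i)\Big|\ge t\Big)\le2e^{-t^2/(2M(\mu+t))},\qquad
\Pb\Big(\sum X_i\ge t\Big)\le(e\mu/t)^{t/M}.
\end{equation}

The next lemma combines Lemmas 2.5 and 2.7 of~\cite{KS}.

\begin{lemma}\label{pm}
Let $1/k\ll\zeta\ll\rho$. Let $F$ be bipartite with parts of size $k$ and all degrees $(1\pm\zeta)\rho k$. Suppose all but $\zeta k^2$ pairs in one part have $(1\pm\zeta)\rho^2k$ common neighbours. Then $F$ has a random perfect matching containing each edge with probability at most $2/(\rho k)$.
\end{lemma}

\begin{lemma}\label{nibble}
Let $\mathcal H$ be a hypergraph with $n^{O(1)}$ edges of bounded size, and edge weights $\omega\le1/L$. Suppose each vertex lies in weight at most $1$ and each pair in weight at most $L^{-2/5}$. Given $n^{O(1)}$ bounded functions $f\ge0$ on $\mathcal H$ with $\sum f\omega=O(n)$, there is a matching $M$ with $f(M)=\sum f\omega\pm o(n)$ for all of them.
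\end{lemma}

\begin{proof}
We use \cite[Theorem 1.2]{EGJ}, which says the following for $\delta\in(0,1)$, $\eps=\delta/(50r^2)$ and large $\Delta$. Let an $r$-uniform hypergraph have degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\eps^2})$ edges. Given at most $\exp(\Delta^{\eps^2})$ non-negative weight functions, some matching receives a $(1\pm\Delta^{-\eps})/\Delta$ fraction of each function whose total is at least $\Delta^{1+\delta}$ times its maximum.

Keep each edge $e$ of $\mathcal H$ independently with probability $L\omega(e)$, and pad the edges with new vertices to a common size. By Chernoff bounds the theorem applies with $\delta=1/3$ and $\Delta=(1+o(1))L$. Functions whose total is too small for it contribute only $o(n)$.
\end{proof}

\begin{lemma}\label{greedy}
Let $\eps\ll\theta$. Suppose the trees have edge-disjoint partial embeddings, and $U$ is an ordered set of unplaced vertices satisfying the following.
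\begin{enumerate}
\item Each vertex of $U$ has degree at most $\eps n$, and at most two neighbours that are placed or earlier in $U$. Each tree has at most $\eps n$ vertices in $U$. The total degree of $U$ is at most $\eps n^2$, and the vertices placed at any $x\in V$ send at most $\eps n$ edges to $U$.
\item There are a graph $\Gamma$ of unused edges and sets $R_w$ of vertices unused by $T_w$ such that any two vertices have at least $\theta n$ common $\Gamma$-neighbours in each $R_w$.
\end{enumerate}
Then $U$ can be placed using $\Gamma$ and the sets $R_w$, so that each host vertex receives total degree at most $2\sqrt\eps n$.
\end{lemma}

\begin{proof}
Place $U$ greedily, avoiding the at most $\sqrt\eps n$ vertices that have received total degree $\sqrt\eps n$ or more. At most $3\sqrt\eps n$ edges of $\Gamma$ are used at any vertex, so there is always a choice.
\end{proof}

\begin{lemma}\label{balance}
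Let $\eps\ll\theta$. Suppose that in an oriented graph on $n$ vertices, each vertex has at least $\theta n$ directed $2$-paths to and from all but three vertices. Then any integer changes of at most $\eps n$ to the outdegrees, with sum zero, can be achieved by reversing at most $\eps^{1/3}n$ arcs at each vertex.
\end{lemma}

\begin{proof}
Move each unit of surplus at a vertex $x$ to a deficient vertex $y$ by reversing $2$-paths from $x$ to $u$ and from $u$ to $y$. Choose each $u$ at most $2\eps n$ times, and each middle vertex at most $\sqrt\eps n$ times. Only $O(\sqrt\eps n)$ paths are unavailable at any step.
\end{proof}

\subsection{Tree partition}

A set $S$ in a rooted tree $T$ is \emph{closed} if it contains the root and the last common ancestor of any two of its vertices. Each component of $T-S$ then has an \emph{upper anchor}, namely the parent of its top vertex, and at most one other neighbour in $S$, its \emph{lower anchor}. A \emph{bridge} is a vertex outside $S$ with a child in $S$. Adding a bridge to $S$, or a child of a vertex of $S$, keeps $S$ closed and does not increase the number of bridges.

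\begin{lemma}\label{cut}
Let $X\subseteq V(T)$, $k,k'\ge1$ and $h=2(|X|+|T|/k+1)$. There is a closed $S\supseteq X$ with $|S|\le h+|T|/k'$ such that the components of $T-S$ have at most $k$ vertices, and there are at most $h$ bridges, each with at most $k'$ children.
\end{lemma}

\begin{proof}
Repeatedly select a lowest vertex whose remaining branch has more than $k$ vertices, and cut off that branch. Adding $X$, the root and all last common ancestors gives a closed set of size at most $h$. Now add bridges with more than $k'$ children while there are any.
\end{proof}

\subsection{High degrees}

\begin{lemma}\label{group}
Consider forests with at most $L^5$ vertices, each with a distinguished vertex. Suppose every vertex has a mark in $\{0,1,2\}$ and at most four weights in $[0,M]$. For any $m$, all but $mn^{o(1)}$ of the forests can be split into \emph{groups} of $m$ with the following properties. The forests of a group have a common vertex set $[r]$, with $1$ distinguished. Each vertex has at most two smaller neighbours. Corresponding vertices have equal marks, and their weights agree up to a factor $1+o(1)$ and an additive error $M/L^6$.
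\end{lemma}

\begin{proof}
A forest with at least two vertices has an independent set of proportional size that avoids the distinguished vertex and has all degrees at most two. Removing such sets in turn gives $O(\log L)$ layers, which we order in reverse. Round weights down to powers of $1+1/\log L$, or to zero if they are below $M/L^6$. The type of a forest lists the number of vertices with each layer, mark and rounded weights. There are $\exp((\log L)^{O(1)})=n^{o(1)}$ types, and we group forests of equal type.
\end{proof}

In Section~\ref{sec:paths} only, certain pairs of vertices in a common cell will be declared \emph{near}, with each vertex near to at most six others. A set is \emph{separated} if it contains no near pair. We call $C\subseteq V$ \emph{$\zeta$-uniform} if
\begin{equation}\label{unif}
|N(S)\cap C|=(1\pm\zeta)p^{|S|}|C|
\end{equation}
for every separated $S\subseteq V$ with $|S|\le6$.

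\begin{lemma}\label{latin}
Let $\zeta\ll p$ and let $C$ be $\zeta$-uniform, with $|C|=m\ge n^{0.01}$. Given boundedly many groups of $m$ forests, there are a tournament on $C$ and edge-disjoint embeddings of the forests in $G[C]$, with separated images, satisfying the following. For each group and each $t$, the map $w\mapsto\phi_w(t)$ is a bijection onto $C$, and $\phi_w(1)\to\phi_w(t)$ if $t>1$.
\end{lemma}

\begin{proof}
Take $\zeta\ll\theta\ll p$ and a random tournament, which orients $G[C]$. Whp any $i\le6$ in- or out-neighbourhoods of distinct separated vertices intersect in $(1\pm2\zeta)(p/2)^im$ vertices.

We treat each group in rounds $t=1,\dots,r$. Let $I_w$ be the image of the vertex $1$ and the smaller neighbours of $t$, with $I_w=\emptyset$ if $t=1$. A \emph{candidate} for $w$ is a common out-neighbour of $I_w$ that is joined to $I_w$ by unused edges and is neither in nor near the image of $\phi_w$. The last conditions exclude $n^{o(1)}$ vertices for each forest, and $n^{o(1)}$ forests for each vertex. An edge can be used in this round only by the forest that takes its head, so it suffices to match forests to candidates.

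First each forest in turn, with probability $\theta$, takes a uniformly random candidate not yet taken. Whp at most $2\theta m$ do so. We check three properties of the remaining forests and vertices, which together imply Hall's condition.

Each forest has at least $\theta m$ candidates. Next fix $y\in C$. Whatever the history, a forest with no vertex at or near $y$ takes an in-neighbour of $y$ in a given round with probability at least $\theta p/5$. As $|I_w|\le3$, whp $y$ is a candidate for at least $\theta^4m$ remaining forests. Finally, among any $\theta^4m$ forests there are $\sqrt m$ whose sets $I_w$ are disjoint, of equal size, and have separated union. By Chebyshev's inequality, all but $O(\zeta m)$ vertices are candidates for one of these. So any $\theta^4m$ forests and $\theta^4m$ vertices include a candidate pair.
\end{proof}

\section{Approximate decomposition}\label{sec:approx}

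In this section
\[\xi\ll1/D\ll\eps\ll\alpha\ll\rho\ll\eta,p,\qquad\eta\le10^{-3},\qquad\delta=D^{-1/3},\qquad m=\lceil n^{0.1}\rceil.\]
We assume that $V$ is partitioned into $\xi$-uniform \emph{cells} of size $m$ or $m-1$, with fewer than $m$ of size $m-1$. There are at most $3n$ trees, each with at most $(1/2+2\eta^2)d$ edges. They have $(1\pm\xi)e(G)$ edges in total, of which at least $\eta nd/2$ are not star edges. In each tree, at most two vertices have a non-zero mark. Until Section~\ref{sec:round}, implicit constants depend only on $\eta$ and $p$.

\subsection{Cores and skeletons}

Apply Lemma~\ref{cut} to the marked vertices of $T_w$ with $k=n/L$ and $k'=n/L^2$. This gives the \emph{core} $H_w$, of size at most $2L^2$. The components of $T_w-H_w$ are \emph{pieces}.

Apply the lemma again, to $H_w$ and its bridges, with $k=D$ and $k'=\sqrt D$. Enlarge the resulting set by the following operations for as long as possible: add a bridge whose parent is in the set; or, if a core vertex has fewer than $n/L^3$ children outside the set, add these children. The result is the \emph{skeleton} $S_w$, of size at most $n/\sqrt D$. The components of $T_w-S_w$ are \emph{jobs}. Lower anchors of jobs are not in the core, and the top of a job is not a bridge. From now on, bridges are those of either $H_w$ or $S_w$. In each tree they have $O(n/\sqrt D)$ children in total.

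We allow a set $\Lambda$ of \emph{reserved leaves}. These lie outside the skeletons, and their parents are neither core vertices nor bridges. Each tree has at most $\alpha n$ of them, and either $\Lambda=\emptyset$ or $|\Lambda|\ge\alpha\rho n^2$. Let $\psi(v)$ be the number of children of $v$ in $\Lambda$.

Give each core vertex four weights: the sums of $1$, $\ch(v)$, $\psi(v)$ and $1_{v\in S_w}$ over its non-core children $v$. Group the cores by Lemma~\ref{group}. The \emph{size} of a group is the total first weight of one of its cores, divided by $d$.

Assign the groups of size at least $\eta^2$ to cells in decreasing order, each to a cell of least current total size (Graham's rule~\cite{Gr}). Distribute the others with at most three per cell. Each cell gets $O(1)$ groups. From each group in a cell of size $m-1$, remove one tree. Let $b(x)$ be the total size assigned to the cell of $x$, let $\bar b$ be its average, and let $c=1/2-\bar b$. Every non-leaf child of a core vertex has a child of its own, so our assumption on star edges gives $c\ge\eta/5$.

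There are at most $n^{0.2+o(1)}$ ungrouped trees. Assign them to distinct cells with $b\le\bar b+c/2$. Embed all cores in their cells by Lemma~\ref{latin}, treating an ungrouped core as one member of a group of copies. Write $C_w$ for the cell of $T_w$. Let $e(x)d$ be the first weight of the ungrouped core vertex at $x$, with $e(x)=0$ if there is none, and put
\[\sigma(x)=1-\frac{e(x)}{1-b(x)}\in[c/3,1].\]
A piece is \emph{irregular} if its upper anchor is placed at a vertex that hosts an ungrouped core vertex, and is \emph{regular} otherwise. Irregular pieces have at most $n^{1.3}$ vertices in total, and $\sigma=1$ at all but $o(n)$ vertices.

\subsection{Transition kernels}

A \emph{kernel} is a positive function on $V^2$ that is constant on products of cells and whose rows have average $1$. Given kernels $P$ and $Q$, we define a density $\mu_v$ on $V$ for each vertex $v$ of a regular piece. If $v$ is its top then $\mu_v=P(\phi(v^-),\cdot)$. Otherwise $\mu_v(y)=n^{-1}\sum_x\mu_{v^-}(x)Q(x,y)$. Put
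\[q(x)=c\sum_v\ch(v)\mu_v(x)\Big/\sum_v\ch(v),\]
summing over the vertices of regular pieces. Note that $\sum_v\ch(v)=(c\pm O(\xi))nd$.

\begin{lemma}\label{kernel}
There are kernels $P,Q$ with values in $[\eta/10,10/\eta]$ such that $P$ and all $\mu_v$ are at most $2-2c$, and $f(x,y)=b(x)P(x,y)+q(x)Q(x,y)$ satisfies $f(x,y)+f(y,x)=1$.
\end{lemma}

\begin{proof}
Suppose first that $u:=b-1/2\le5\eta^2$ everywhere. Put
\[\mu=\frac{1-b}{1-\bar b},\qquad P(x,y)=\mu(y),\qquad Q(x,y)=\frac{c+2u(x)u(y)}{2c(1-b(x))}.\]
These are kernels with the required bounds, as $u$ has average $-c$ and $2u(x)u(y)\ge-c/2$. Since $\mu(x)Q(x,y)$ is symmetric, every $\mu_v$ equals $\mu$, and $q=c\mu$. The identity follows from $b(x)(1-b(y))+b(y)(1-b(x))=1/2-2u(x)u(y)$.

Otherwise, after the first stage of the assignment the fullest cell had total $M>1/2+2\eta^2$, and so at least two groups. If its last group has size $s$, then every cell had total at least $\max(s,M-s)$. Hence $\min b>1/4$ and $\max b-\min b\le\bar b+3\eta^2$. For $t\in[0,1]$ put
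\[\ell=\tfrac12+t(b-\bar b),\qquad P(x,y)=Q(x,y)=\frac{1/2+\ell(x)-\ell(y)}{\ell(x)}=1-\frac{t(b(y)-\bar b)}{\ell(x)}.\]
Here $1/4+c\le\ell\le1$, and the first numerator is at least $c/2$, which gives the required bounds. Each $\mu_v$ is an average of rows of $P$. So $q=c-c\theta t(b-\bar b)$, where $\theta=\theta(t)>0$ is continuous. By the intermediate value theorem we can choose $t$ with $t=1-c\theta t$. Then $b+q=\ell$, so $f(x,y)=1/2+\ell(x)-\ell(y)$.
\end{proof}

Let $\Pi_v$ be the kernel for the step from $v^-$ to $v$. In regular pieces it is $P$ or $Q$, as above. For the top of an irregular piece anchored at $x$, we use the row
\[\frac{\sigma(x)b(x)P(x,\cdot)+1-\sigma(x)}{b(x)+e(x)},\]
which is a convex combination of $P(x,\cdot)$ and $1$. For all its other steps we use $P$. The resulting densities $\mu_v$ are again at most $2-2c$.

\subsection{A fractional decomposition}

We place the remaining skeleton vertices at random, tree by tree and piece by piece, from the top down. Then we place each job from the top down, independently of the other jobs. We keep the outcome of the first stage. The second stage serves only to define a distribution $\omega$ on the embeddings of each job.

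In both stages, a vertex $v$ of $T_w$ goes to an admissible $y$ with probability proportional to $\sigma(y)\Pi_v(\phi(v^-),y)$, or to $\sigma(y)\mu_v(y)$ if $v^-$ is unplaced. Here $y$ is \emph{admissible} if:
\begin{itemize}[topsep=2pt,itemsep=0pt]
\item it is joined to the images of all placed neighbours of $v$ by edges not used by any skeleton;
\item it is not in $C_w$, and is neither in nor near the current image of $S_w$;
\item when $v$ is in a job, $y$ is not in the cell of an anchor or an earlier vertex of that job.
\end{itemize}

Given the skeletons, the \emph{load} of a slot or edge is the expected number of times that jobs use it. A \emph{hub edge} joins a core vertex to a job. Let $g(x,y)$ be the expected number of reserved leaves placed at $y$ with parent at $x$.

\begin{lemma}\label{frac}
Whp the skeletons are embedded, every placement hits any given vertex with conditional probability $O(1/n)$, and the following hold.
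\begin{enumerate}
\item Each host vertex lies in at most $\delta n$ skeleton images and on at most $\delta n$ skeleton edges, and it anchors $O(n)$ jobs.
\item For any $w$, $x$ and cell $C$, at most $n/\sqrt L$ jobs of $T_w$ have a non-core upper anchor in $C$, and at most $n/\sqrt L$ jobs of trees assigned to $C$ have a non-core upper anchor at $x$.
\item Slots have load at most $1-10\rho$. Edges have load at most $1+O(\delta)$, of which hub edges contribute at most $1-10\rho$. The edge loads at each vertex sum to at least $d-O(\delta n)$.
\item If $\Lambda\ne\emptyset$ then $g\le\alpha/\rho$, and each vertex is on at most $\eps n$ edges $xy$ with $\min(g(x,y),g(y,x))<\alpha\rho^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stop the process if (i) fails. Until then, the admissible set for $v$ is all but $O(\delta n)$ of the common neighbourhood of a separated set of size at most two. So all conditional probabilities are $O(1/n)$. Pieces have at most $n/L$ vertices, so \eqref{conc} gives (ii) and the non-core contributions to (i). The core contributions are bounded because corresponding weights in a group agree, and each cell has $O(1)$ groups. In the same way, the skeleton vertices at any $x$ have $O(n)$ children and grandchildren in total within pieces.

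By \eqref{unif}, each step selects a cell with the distribution prescribed by $\Pi_v$ or $\mu_v$, up to $O(\delta)$ in total variation. The kernels are bounded below, so they contract total variation and these errors do not accumulate. Thus, given the history before its piece, the cell of $\phi(v)$ follows $\mu_v$ up to $O(\delta)$. Given the skeletons, the cell of a job vertex $v$ with upper anchor at $x$ similarly follows $\Pi^v(x,\cdot)$, where $\Pi^v$ is the composition of the kernels from the anchor to $v$.

We need pointwise versions of these statements. Fix $y$, and let $v$ be a non-core vertex of $T_w$ that is not a bridge. If $v\in S_w$, put $\Phi_v=1_{\phi(v)=y}$. If $v$ is in a job with upper anchor at $x$, put $\Phi_v=1_{y\notin C_w}\sigma(y)\Pi^v(x,y)/n$, multiplied by $1_{xy\in G}/p$ if $v$ is the top of the job. Put $m_v=\sigma(y)\mu_v(y)/n$, multiplied by $1_{\phi(v^-)y\in G}/p$ if $v$ is the top of its piece. We claim that
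\begin{equation}\label{point}
\Pb(\phi(v)=y\mid\text{skeletons})\le(1+O(\delta))\Phi_v,\qquad
\mathbb E(\Phi_v\mid\text{history before the piece})\le(1+O(\delta))m_v.
\end{equation}
Moreover, both hold with equality up to a factor $1\pm O(\delta)$ unless $y$ is \emph{obstructed} for $v$ at the time of conditioning. This means that $y$ is in $C_w$ or the cell of an anchor of the job of $v$, or is in or near $\phi(S_w)$, or is joined to the image of a skeleton parent of $v$ by a skeleton edge.

The claim is immediate when $v^-$ is already placed, or when $v$ is the skeleton top of a job's ancestor chain with no placed parent, as $v$ then goes directly to its stated distribution. Otherwise, apply \eqref{unif} to the placed neighbours of $v^-$ together with $y$. It shows that requiring $\phi(v^-)\in N(y)$ multiplies the distribution of the cell of $\phi(v^-)$ by $p$, up to $O(\delta)$. The events that $y$ becomes inadmissible during the intervening steps, or that this set is not separated, have probability $O(\delta)$. Combining this with the previous paragraph proves the claim.

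By (i) and the bound on grandchildren, the sum of $1+\ch(v)$ over all $v$ for which $y$ is obstructed is $O(\delta n^2)$. Let $\kappa$ be one of $1$, $\ch$, $\psi$, $1_\Lambda$. Each piece contributes $O(n/L)$ to $\sum\kappa(v)\Phi_v$, so \eqref{conc} applies to this sum. Whp bridges and irregular pieces contribute $O(\delta n)$. In $\sum\kappa(v)m_v$, the factors $1_{\phi(v^-)y\in G}/p$ average to $1$ by \eqref{unif}, since corresponding core vertices of a group fill a cell and have matching weights. Hence whp
\begin{equation}\label{est}
\sum_v\kappa(v)\,\Pb(\phi(v)=y\mid\text{skeletons})=\frac{\sigma(y)}n\sum_v\kappa(v)\mu_v(y)\pm O(\delta n),
\end{equation}
with both sums over non-core vertices.

For a slot $(w,y)$, sum $\Phi_v$ over the job vertices of $T_w$. Each piece contributes $O(1/L)$, and bridges add $O(\delta)$ to the load. By \eqref{conc} and \eqref{point}, the load is whp at most $(2-2c)(1/2+2\eta^2)+O(\delta)\le1-10\rho$.

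Next consider an edge $xy$. Edges from a bridge to its parent or lower anchor contribute $O(\delta)$ to its load. By \eqref{est} with $\kappa=\ch$, the non-core vertices at $x$ have $\sigma(x)q(x)d\pm O(\delta n)$ children in expectation. So the load with the parent at $x$ is at most $M(x,y)+O(\delta)$, where
\[M(x,y)=\sigma(x)\sigma(y)f(x,y)+(1-\sigma(x))\sigma(y).\]
We have $M(x,y)+M(y,x)=1-(1-\sigma(x))(1-\sigma(y))$. The term $\sigma(x)\sigma(y)q(x)Q(x,y)$ is $\Omega(1)$ and does not come from hub edges. This gives the upper bounds in (iii). By \eqref{unif} and \eqref{est}, with $\kappa=\ch$ and $\kappa=1$, the total loads leaving and entering a vertex agree with the corresponding sums of $M$ up to $O(\delta n)$. This gives the lower bound.

Finally, let $\psi^*(x)=\sum_v\psi(v)\mu_v(x)/(nd)$, which is $\Omega(\alpha\rho)$ and $O(\alpha)$. As above,
\[g(x,y)\le\sigma(x)\sigma(y)\psi^*(x)Q(x,y)+O(\delta).\]
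By \eqref{est} with $\kappa=\psi$ and $\kappa=1_\Lambda$, the two sides have the same row and column sums over $G$, up to $O(\delta n)$. This implies (iv).
\end{proof}

\subsection{Hypergraph matchings}\label{sec:round}

Fix the skeleton embeddings. For cells $C,C'$, possibly equal, their \emph{block} consists of the edges between them and the slots $(w,y)$ such that $C_w$ and the cell of $y$ are $C$ and $C'$ in some order.

We choose a random \emph{reserve}. Independently for each slot $(w,y)$, put $y$ into one of $R^0_w,R^1_w,R^2_w$, with probability $\rho$ each. Independently for each edge $xy$, make it an arc $x\to y$ or $y\to x$ of a graph $A$, with probabilities $g(x,y)$ and $g(y,x)$. We also allow a further independent random set of \emph{pinned} slots, which is independent between blocks and contains each slot with probability at most $\rho$. All these edges and slots are \emph{reserved}.

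Delete the leaves of $\Lambda$ from the jobs. Fix a set $U$ of job vertices, and let $\bar u(w,x)$ be the expected number of vertices of $U\cap T_w$ placed at $x$ under $\omega$.

\begin{lemma}\label{round}
Whp the reserve is such that the embeddings extend edge-disjointly to some of the jobs, using nothing reserved, with the following properties.
\begin{enumerate}
\item Each tree has at most $\eps n$ vertices in omitted jobs. Each host vertex anchors at most $\eps n$ omitted jobs, and is on at most $\eps n$ edges that are neither used nor reserved.
\item Let $u(w,x)$ indicate that a vertex of $U\cap T_w$ is placed at $x$. Then
\[\sum_wu(w,x)=\sum_w\bar u(w,x)\pm\eps n,\qquad\sum_{w:\,y\in R^i_w}u(w,x)=\rho\sum_w\bar u(w,x)\pm\eps n\quad(y\ne x),\]
and $\sum_{x:\,xy\in A}u(w,x)\le(2\alpha/\rho)\sum_x\bar u(w,x)+\eps n$ whenever $y\notin\phi(S_w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
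A hub edge of $T_w$ placed from $x$ to $y$ uses the \emph{hub pair} $\{xy,(w,y)\}$, which lies within one block. Let $\pi$ be the expected number of uses of this pair. A core vertex that anchors a job anchors at least $n/L^3$ jobs, so $\pi=0$ or $\pi=\Omega(L^{-3})$.

By Lemma~\ref{frac}(iii), dividing each $\pi$ by the probability that neither member of the pair is reserved gives a fractional matching between edges and slots. This is a bipartite fractional matching, so it is an average of matchings. Choose a random matching with these marginals, independently for each block and independently of the reserve.

Call a hub pair \emph{available} if it is matched and neither member is reserved; this has probability $\pi$. Call a single edge or slot \emph{available} if it is neither reserved nor in an available pair. This has probability at least $\rho$. By Lemma~\ref{frac}(iii), that probability is also at least the load of the element outside hub pairs and reserved leaves, minus $O(\delta)$.

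Regard an embedding $e$ of a job as a hyperedge. It contains the job and its \emph{resources}: its hub pair, if any, and its other edges and slots. By admissibility, these resources lie in distinct blocks. Put
\[\omega'(e)=\omega(e)\prod_{z}\frac{1_{z\text{ available}}}{\Pb(z\text{ available})},\]
with the product over its resources $z$. Then $\mathbb E\omega'(e)=\omega(e)$. Also $\omega'(e)=O(L^3\omega(e))$, and $\omega'(e)=O(\omega(e))$ if $e$ has no hub pair. Implicit constants may depend on $D$ and $\rho$ in the concentration estimates that follow.

Fix a job or resource $z$, and a block $\mathcal Q$ not containing $z$. We bound the $\omega$-weight of hyperedges that contain $z$ and meet $\mathcal Q$. Prescribing the image of a job vertex costs a factor $O(1/n)$, and prescribing its cell costs $O(m/n)$. So hyperedges in which meeting $\mathcal Q$ prescribes the cell of a vertex not already fixed by $z$ have weight $O(m/n)$. The other possibilities are as follows.
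\begin{itemize}[topsep=2pt,itemsep=0pt]
\item $z$ is an edge with both ends in the job, and $C_w$ or the cell of an anchor is prescribed. There are $O(mn)$ such jobs, giving weight $O(m/n)$.
\item $z$ is a slot $(w,y)$ and the cell of an anchor is prescribed, or $z$ is an edge at an anchor and $C_w$ is prescribed. For lower anchors there are $O(m)$ such jobs, giving weight $O(m/n)$. For upper anchors there is no hub pair, and Lemma~\ref{frac}(ii) gives weight $O(L^{-1/2})$.
\end{itemize}
Thus all $\omega'$-codegrees are $O(L^{-1/2})$. Given the state of the block of $z$, the $\omega'$-degree of $z$ is a function of independent blocks, and its Lipschitz constants have sum of squares $O(L^{-1/2}+L^6m/n)$. So whp all degrees are within $o(1)$ of their conditional means.

This mean is $1$ for jobs and available pairs, and at most $1+O(\delta/\rho)$ for available edges and slots. For an available edge of load $\lambda$, it is at least $1-\max(1-\lambda,0)/\rho$. By Lemma~\ref{frac}(iii), these deficits sum to $O(\delta n/\rho)$ at each vertex.

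Next consider the three sums in (ii), with $u$ replaced by its $\omega'$-weight. Each is a function of the blocks whose Lipschitz constants are $O(L^3m)$ and sum to $O(L^3n)$. So each is whp within $o(n)$ of its mean. The events $y\in R^i_w$ and $xy\in A$ are independent of $\omega'(e)$ for the relevant $e$, unless $e$ places a vertex at $y$. Such $e$ contribute $o(n)$. Hence the means are as claimed in (ii).

Divide $\omega'$ by $1+O(\delta/\rho)$ and apply Lemma~\ref{nibble}. We use the functions that count the vertices of each tree, the jobs anchored at each host vertex, the edges at each host vertex, and the sums in (ii).
\end{proof}

\section{Exact decomposition}

We prove Theorem~\ref{flex} in Sections~\ref{sec:pegs}--\ref{sec:paths}, and then Theorem~\ref{stars}. For the former, choose $\eta_1\ll1/K\ll\alpha\ll\rho\ll\eta,p$. We are in \emph{Case S} if at least $\eta_1n^2$ leaves have a neighbour of degree less than $n/L^3$, and in \emph{Case P} otherwise. Cells are chosen at random, so they are uniform by typicality, after adjusting $\xi$.

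\subsection{Assigning pegs}\label{sec:pegs}

In both cases the last unplaced vertices are \emph{pegs}, which have one or two neighbours, all placed. The image of the neighbourhood of a peg is its \emph{site}. Each site $\tau$ has a \emph{pool} $Y_\tau$ of vertices joined to all of $\tau$. The edges between sites and their pools will partition the unused edges. Let $\psi(w,\tau)$ count the pegs of $T_w$ at $\tau$.

\begin{lemma}\label{pegs}
Let $\zeta\ll\rho$ and $\theta>0$. Suppose there are at most $n$ sites, each $\tau$ has exactly $|Y_\tau|\ge\theta n$ pegs, and $\psi\le n/L$. Given sets $R_w$, let $F_\tau$ join each peg of $T_w$ at $\tau$ to $Y_\tau\cap R_w$. Suppose each $F_\tau$ satisfies the hypotheses of Lemma~\ref{pm}, and
\begin{equation}\label{slot}
\sum_{\tau:\,y\in Y_\tau}\psi(w,\tau)/|Y_\tau|\le\zeta\qquad\text{whenever }y\in R_w.
\end{equation}
Then the $F_\tau$ have perfect matchings that together use each slot at most once.
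\end{lemma}

\begin{proof}
Process the sites in turn. Delete from $F_\tau$ the edges whose slots are already used, and choose a matching by Lemma~\ref{pm}. This is possible while every vertex of every $F_\tau$ has lost at most $\sqrt\zeta|Y_\tau|$ edges. By \eqref{slot}, the conditional probabilities of using any given slot sum to at most $2\zeta/\rho$. So the conditional means of the loss at any vertex of $F_\tau$ sum to at most $2\zeta|Y_\tau|/\rho$. Each step increases this loss by at most $n/L$, so by \eqref{conc} whp the process is completed.
\end{proof}

\subsection{Small stars}

In Case S we choose the constants of Section~\ref{sec:approx} afresh, with $\rho\ll\eta_1$. At least $\eta_1n^2/2$ leaves are eligible for $\Lambda$. If half of these have skeleton parents, we take $\Lambda$ among those. Otherwise the eligible leaves have at least $\eta_1n^2/(4D)$ distinct parents. In that case we choose the constants once more, with the new $\rho$ much smaller than this proportion, and take at most one leaf from each parent. So we can choose $\Lambda$ such that either
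\begin{center}
(a) all its parents are in skeletons, \quad or \quad (b) its parents are distinct job vertices.
\end{center}
The leaves of $\Lambda$ are the pegs, and the sites are single vertices. Take $\eps\ll\kappa\ll\alpha$.

Apply Lemmas~\ref{frac} and~\ref{round}, with $U$ the set of parents in case (b), and remove $\phi(S_w)$ from each $R^i_w$. Put $a(x)=\sum_yg(x,y)$, which is the expected number of pegs at $x$. Lemma~\ref{frac}(iv) and Chernoff bounds give the following whp.

We have $a(x)\ge\alpha\rho^3n$, and $x$ has $a(x)\pm o(n)$ out-neighbours in $A$. Up to $2\eps n$, a proportion $\rho$ of them lie in each $R^2_w$, and a proportion $\rho^2$ in each $R^2_w\cap R^2_{w'}$ with $w\neq w'$. Any two vertices are joined by $\alpha^3n$ directed $2$-paths, and have $\alpha^3n$ common neighbours in each $R^0_w$.

Embed the omitted jobs by Lemma~\ref{greedy}, using $A$ and the sets $R^0_w$. We claim that we can also arrange:
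\begin{enumerate}[label=(S\arabic*)]
\item $\sum_w\psi(w,x)=a(x)\pm\kappa n$, and $\sum_{w:\,y\in R^i_w}\psi(w,x)=\rho a(x)\pm\kappa n$ for $y\ne x$;
\item $\sum_{x:\,xy\in A}\psi(w,x)\le3\alpha^2n/\rho$ for $y\in R^2_w$;
\item any $h\le\kappa n$ trees have fewer than $\alpha^2nh$ pegs on any $h$ vertices.
\end{enumerate}
In case (b) we have $\psi\le1$. This gives (S3), while (S1) and (S2) follow from Lemmas~\ref{frac}(i) and~\ref{round}(ii).

In case (a), $\psi\le n/L$ is fixed before the reserve, so we use Chernoff bounds for (S1) and (S2). For (S1) we must also bound the number of pegs at $x$ in trees whose skeleton image contains $y$. Each tree contributes at most $n/L$, and the conditional means sum to $O(\delta n)$, so by \eqref{conc} this number is whp $O(\delta n)$. For (S3), the conditional means for given trees and vertices sum to $O(h^2)$. By \eqref{conc} the failure probability is at most $2^{-\alpha^2hL}$, which allows a union bound over the $(3n)^{2h}$ choices.

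Orient the unused edges outside $A$ arbitrarily; they have maximum degree at most $\eps n$. We cover them one head $y$ at a time. By (S1), each tail $x$ has at least $\alpha^2n$ unplaced pegs in trees with $y\in R^1_w$. By (S3) and Hall's theorem, we can choose such pegs for all tails from distinct trees. Place them at $y$.

All unused edges now lie in $A$, and their number equals the number of unplaced pegs. By Lemma~\ref{balance}, we can reverse $O(\kappa^{1/3}n)$ arcs at each vertex so that each outdegree equals the number of pegs there. Take the out-neighbourhoods as pools. By (S1), (S2) and the properties of $A$, Lemma~\ref{pegs} applies with the sets $R^2_w$ and $\zeta=\alpha^{1/3}$. This completes Case S.

\subsection{Paths}\label{sec:paths}

Here $\xi\ll\xi'\ll1/D\ll\eps\ll1/K\ll\kappa\ll\alpha$. Deleting the star edges leaves trees with at least $\eta nd$ edges and at most $2\eta_1n^2$ leaves in total. A tree with $\ell$ leaves splits into fewer than $2\ell$ paths whose internal vertices have degree two. Hence there is a set $W_P$ of $\rho n$ trees, each containing $\rho n/K$ disjoint paths of length $2K+4$ all of whose vertices have degree two.

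In each tree with at least two edges, choose two \emph{parity leaves}. Mark each vertex by its number of parity leaves. We may assume the paths avoid the marked vertices.

\step{The absorber}
Give each cell a random cyclic order. A site is a pair of consecutive vertices. Two vertices are near if they are within three steps in the same cell. A \emph{square} is the $K_{2,2}$ between two sites that are in different cells or more than $2K$ steps apart.

Select each square independently with probability $\alpha$. Keep those that lie in $G$ and share no edge with another selected square, and orient each from one site to the other at random. Let $A$ be their union. The pool of a site consists of the vertices of the sites to which it points. Put $\nu=\alpha(1-\alpha)^8p^4$. Whp:
\begin{enumerate}[label=(P\arabic*)]
\item the cells are $\xi'$-uniform in $G'=G-A$;
\item pools have size $(\nu\pm\xi')n$, and each vertex has $(2\nu\pm\xi')|C|$ in-neighbours and $(2\nu\pm\xi')|C|$ out-neighbours in each cell $C$;
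\item any two vertices lie together in $\alpha^3n$ pools, and any two disjoint sites are joined by $\alpha^3n$ directed $2$-paths of squares.
\end{enumerate}
To see this, note that by typicality and the random ordering, the adjacencies of three consecutive vertices to any fixed $18$ vertices are distributed in each cell as independent bits of density $p$, up to $O(\xi)$. Whether $xy\in A$ depends only on the selections around $xy$, and on the adjacencies between $x$, $y$ and their immediate neighbours in the orders. For distinct $y$ in a separated set these data are disjoint, so the expected counts factorise. Bounded differences give concentration.

\step{The approximate step}
Let $k=\nu n^2/(K|W_P|)$. In each tree of $W_P$, shorten $k$ of the paths to length four. This removes about $2\nu n^2$ edges, which is about $e(A)$. So Section~\ref{sec:approx} applies to $G'$ and the shortened trees, with $\Lambda=\emptyset$. Let $U$ consist of the job vertices that are parity leaves or lie on shortened paths.

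An \emph{interval} is a set of $K+1$ consecutive vertices. For each $w\in W_P$, select intervals independently, and keep those disjoint from all the other selected ones. Choose the selection probability so that each interval is kept with probability $(1-\eps)k/n$. The slots of kept intervals are pinned, so each slot is pinned with probability $O(\alpha/\rho)\le\rho$.

Apply Lemmas~\ref{frac} and~\ref{round}. Remove the pinned vertices and $\phi(S_w)$ from each $R^i_w$, and discard the intervals of $w$ that meet $\phi(S_w)$. Discard at most one further copy of each interval, spreading these evenly over the trees, so that each interval is kept by an even number of trees. Chernoff bounds and Lemma~\ref{frac}(i) give the following whp.
\begin{enumerate}[label=(P\arabic*),start=4]
\item Each $w\in W_P$ keeps between $(1-1/K)k$ and $k$ intervals. Each site lies in $(\nu\pm\kappa)n$ kept intervals.
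\item Any two vertices have $\alpha^4n$ common $A$-neighbours in each $R^i_w\cap R^i_{w'}$.
\item For any four consecutive vertices and any five vertices outside their cell, at least $\alpha^2n$ trees have the four in a kept interval and the five in $R^1_w$.
\item With one peg of $T_w$ at each site in its kept intervals, and with $R_w=R^2_w$, the degree and codegree conditions of Lemma~\ref{pegs} hold with $\zeta=\sqrt\alpha$. Each vertex forms a square with at most $3\nu^2n/\rho$ sites of any one tree.
\end{enumerate}

Embed the omitted jobs by Lemma~\ref{greedy}, using $A$ and the sets $R^0_w$. By Lemmas~\ref{frac}(i) and~\ref{round}(ii), each host vertex now carries $O(n/K)$ parity leaves and vertices of shortened paths. Unplace the parity leaves of grouped trees and the interiors of the shortened paths, and restore the lengths of the paths.

For each kept interval, take one path $u_0\dots u_{2K+4}$ of its tree and place $u_2,u_4,\dots,u_{2K+2}$ along the interval. The vertices between these are the pegs. Use Lemma~\ref{greedy} again to place $u_1$, $u_{2K+3}$ and the interiors of the paths that have no interval.

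\step{Parity}
There are $N'\ge1.8n$ unplaced parity leaves. Their parents are marked core vertices, so all vertices of a cell carry the same bounded number of them. Allow a leaf of $T_w$ with parent at $x$ to go to $y\in R^1_w$ if $x\to y$ is an unused arc of $A$. By (P2) and Chernoff bounds, each leaf has $(1\pm0.1)2\nu\rho n$ options, and each $y$ is an option for $(1\pm0.1)2\nu\rho N'$ leaves. So by Hall's theorem any set of vertices can be matched to leaves.

Do this for those $y$ whose unused degree differs in parity from the number of unplaced parity leaves with parent at $y$. The number of remaining leaves is even and at least $0.8n$. Pair them so that partners belong to different trees and have parents at different vertices. By (P5) we can place each pair at a common vertex, using $A$ and the sets $R^1_w$, and using each host vertex boundedly often. Now all unused degrees are even.

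Delete from $A$ every square that has had an edge used, and let $Z$ consist of the unused edges outside $A$. Then $Z$ has even degrees, all at most $\kappa n$. Each site has an even number of pegs and each peg needs two edges, so $4$ divides $e(Z)$.

\step{Covering $Z$}
To \emph{link} distinct vertices $x,x'$, we choose a site $\{b,b'\}$ whose pool contains both and remove both from that pool. This releases the two paths $xbx'$ and $xb'x'$.

First link consecutive vertices in some ordering of $V$, and add the released edges to $Z$. Now $Z$ has an Euler tour $x_0x_1\dots x_{4h}$. For $0<i<h$, choose another vertex $y_i$ and link it to both $x_{2i}$ and $x_{4h-2i}$. This gives two trails of length four between these vertices, which we use as the rungs of a ladder. The faces of the ladder partition the tour and the rungs into closed trails, each made of two, four or six paths of length two.

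Take one of these trails, and let $v_1,\dots,v_{2r}$ be the ends of its $2$-paths in order. Choose four consecutive vertices, from $z$ to $z'$, in a cell that the trail avoids. Link $v_i$ to $z$ for odd $i$, and to $z'$ for even $i$. Use sites outside this cell that are disjoint from each other and from the trail. The trail and these links split into $2r$ paths of length six from $z$ to $z'$. By (P6), each can replace the segment with three pegs from $z$ to $z'$ in some tree, with its five internal vertices in $R^1_w$.

All these choices can be made greedily. There are $O(\kappa n^2)$ links and paths. Choose each vertex as $y_i$ or $z$ only $O(\kappa n)$ times, each site for at most $\sqrt\kappa n$ links, and each tree for at most $\sqrt\kappa n$ paths. Then each vertex is involved $O(\sqrt\kappa n)$ times. So at each step only $O(\sqrt\kappa n)$ of the options in (P3) and (P6) are unavailable.

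Now all unused edges join sites to their pools. At each site, the size of the pool and the number of pegs are both even, and they differ by $O(\sqrt\kappa n)$. Their totals are equal. Reversing an intact square moves two units of pool size between its sites. So by (P3) and Lemma~\ref{balance} we can make the two numbers equal at every site, changing each pool by $O(\kappa^{1/6}n)$ vertices. By (P7), Lemma~\ref{pegs} applies with $\zeta=\alpha^{1/3}$. This proves Theorem~\ref{flex}.\qed

\subsection{Covering a small set}

If nearly $n$ of the trees are large stars, the other trees must cover all edges between the vertices that are not centres. The next lemma achieves this. From now on there are no near pairs.

\begin{lemma}\label{cover}
Let $\beta\ll p$. Let $B'$ be an ordered set of at most $\beta n$ vertices, in which every segment $C$ of length at least $n^{0.01}$ satisfies \eqref{unif} with $\zeta=\sqrt\beta$ for all $|S|\le18$. Take $|B'|$ trees, each with between $d/4$ and $d/2$ edges and maximum degree below $0.3d$. Then they have partial embeddings that decompose $G[B']$ such that:
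\begin{enumerate}
\item the vertices placed at any $x\in B'$ have total degree at most $0.31d$;
\item the placed vertices of each tree lie in a subtree, and the unplaced vertices of these subtrees satisfy Lemma~\ref{greedy}(i) with $\eps=\sqrt\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\beta\ll1/K\ll p$. We maintain a final segment $B''$ of size $j$ and a set of $j$ untouched trees, such that the uncovered edges are exactly those of $G[B'']$.

Suppose $j>n^{0.1}$. In each untouched tree $T$, take a lowest vertex $r$ with at least $Kj$ proper descendants. Add branches at children of $r$, smallest first, until we have a subtree $T'$ rooted at $r$ with between $Kj$ and $2Kj$ edges. It contains at least a proportion $Kj/n$ of the children of $r$, and all children of its other vertices. A vertex is \emph{heavy} if its degree in $T'$ is at least $j/L^3$. The tree is \emph{heavy} if its heavy vertices have at least $10j$ children in $T'$.

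\step{Many heavy trees}
Suppose at least $n^{0.05}$ trees are heavy. In each, let the core be the closure of the heavy vertices in $T'$; it has at most $L^4$ vertices. Call a child of a core vertex \emph{usable} if it is not in the core, is not a bridge, and has at most $K$ children. There are at least $7j$ usable vertices.

Weight each core vertex by its numbers of children in $T'$ and of usable children. Mark $r$, and distinguish a core vertex with the most usable children. Lemma~\ref{group} gives a group of $n^{0.01}$ cores. Embed it by Lemma~\ref{latin} in the initial segment $C$ of $B''$ of that size.

Give each $y\in B''$ an index $t(y)$, with $t(y)=1$ on $C$, so that no index $t$ occurs more often than vertex $t$ has usable children in any of these trees. Consider an uncovered edge $xy$ with $x\in C$, where either $y\notin C$, or $y\to x$ in the tournament. Cover it by placing at $y$ a usable child of $t(y)$, in the tree with $\phi_w(t(y))=x$. The embeddings remain injective, and their domains remain closed in $T'$.

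All edges at $C$ are now covered, so we remove $C$ and these trees. The core vertices at any $x\in C$ have total degree at most $0.3d+3Kj$.

\step{Few heavy trees}
Otherwise we finish using Theorem~\ref{flex}. Let $d''$ be the average degree of $G[B'']$ and put $R=K^{0.6}$. Fix a tree that is not heavy. The \emph{minimal subtree} at $v\in T'$ consists of $v$ and, recursively, the minimal subtrees at its $\lfloor\ch_{T'}(v)/R\rfloor$ children with the smallest branches. It has at most $1+10j/R+2Kj/R^2\le10^{-7}d''$ vertices.

Start with the minimal subtree at $r$, and repeatedly add the minimal subtree at a missing child. Use a child of a non-heavy vertex when possible, and otherwise the missing child with the largest branch. Stop when the resulting subtree $F$ has at least $(1/2+10^{-7})d''$ edges.

A step of the second kind enters a branch with at least $K/20$ vertices. Before the next such step, we add either this whole branch or a new heavy vertex. So heavy vertices have at most $10j/R+20j/K+O(L^3)$ children in $F$. In particular, most edges of $F$ are not star edges with respect to the host $G[B'']$.

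Take such subtrees until they have at least $e(G[B''])$ edges, and trim the last to get equality. By Theorem~\ref{flex} with $\eta=10^{-3}$, they decompose $G[B'']$. Except in the last tree, $\deg_T(v)\le3R(n/Kj)\deg_F(v)$ for all $v\in F$. So this step places total degree at most $3K^{-0.4}n+0.3d$ at each vertex.

\step{Few vertices}
Finally suppose $j\le n^{0.1}$. While some untouched tree has a vertex of degree at least $n^{0.2}$, place that vertex at the first vertex $x$ of $B''$. Cover the edges at $x$ with neighbours of degree at most $2n^{0.8}$, and remove $x$ and this tree. Each tree left after this has $j$ edges at mutual distance at least three, within a subtree of size $n^{0.9}$. As $K_j$ is a union of $j$ matchings, these trees cover what remains of $G[B'']$.

Over all steps, the children and neighbours used to cover edges at removed vertices add degree at most $(K+1)\beta n+2n^{0.9}$ at any vertex. This gives (i). For (ii), use $T'$, $F$, the placed star or the subtree of size $n^{0.9}$, as appropriate. Root it at a placed vertex and order it from the top down.
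\end{proof}

\subsection{Large stars}

We now prove Theorem~\ref{stars}. Let $N$ be the number of trees, so $n\le N\le2n$. All but at most one have more than $d/4$ edges. Take $\eta\ll\gamma\ll p$ and $m=\lceil n^{0.1}\rceil$.
\begin{itemize}[topsep=2pt,itemsep=0pt]
\item If $N\le(1+\gamma)n$, put $h=N-n$, $\beta=3\gamma$ and $\gamma_0=0.1$.
\item Otherwise take $h\in[m]$ with $h\equiv N-n\pmod m$, and put $\beta=\eta^{1/3}$ and $\gamma_0=\gamma/10$.
\end{itemize}
In both cases we can choose $\eps$ with $\beta\ll\eps\ll\gamma_0,p$.

A \emph{centre} is a tree vertex $a$ with $\ell(a)\ge n/L^4$ leaf children. Set aside the $2h$ smallest trees. Also set aside the at most $2\sqrt\eta n$ trees with more than $\sqrt\eta d$ edges that do not join a centre to a leaf. In each other tree, let the core be the closure of the centres. Weight each core vertex by its number of leaves if it is a centre (zero otherwise), and by its number of other children. Distinguish a centre, and form groups of $m$ by Lemma~\ref{group}.

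Let $\mathcal B$ consist of all ungrouped trees, including those set aside. Then $|\mathcal B|\le\beta n$, and $j=|\mathcal B|-h$ satisfies $m\mid n-j$.

\step{The set $B$}
Pair up the $2h$ smallest trees. Call a pair \emph{critical} if it has more than $0.99d$ edges, and suppose there are $i\ge1$ critical pairs. Define the deficiency of a tree to be $d/2$ minus its number of edges. The deficiencies sum to $(N-n)d/2$, and every pair has deficiency less than $d/2$. If some critical pair has deficiency $\Delta$, then each unpaired tree has deficiency at most $\Delta/2$. Hence
\[(N-n)d/2\le(h-i)d/2+0.01id+(N-2h)\Delta/2.\]
This gives $\Delta\ge0.98id/n$.

Call a tree \emph{starry} if it has a vertex of degree at least $0.3d$, its \emph{hub}. If both trees of a pair are starry, glue them at their hubs. From every other pair, designate a tree that is not starry as \emph{spare}, taking the smaller if there is a choice. This leaves $j$ trees of $\mathcal B$ that are not spare. Those that are not starry have more than $d/4$ edges.

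Let $i'\le i$ be the number of glued critical pairs. Choose $J\subseteq V$ of size $i'$ maximising $\sum_{x\in J}\deg(x)-e(G[J])/2$. Compare $x\in J$ with an average vertex outside $J\sm\{x\}$. As all degrees are at most $1.01d$, we get
\[\deg(x)-\tfrac12\deg_J(x)\ge\frac{nd-1.52(i'-1)d}{n-i'+1}\ge d-0.6id/n.\]
Orient $G[J]$ so that in- and outdegrees differ by at most one, and orient all other edges at $J$ away from $J$. By integrality, each $x\in J$ has outdegree at least the number of edges in any critical pair.

Extend $J$ to a set $B$ of size $j$ by a random ordered sample. Place the hubs of the glued critical pairs on $J$, and the other hubs on the first vertices of the sample. The remaining set $B'$ whp satisfies the hypothesis of Lemma~\ref{cover}, and we cover $G[B']$ using the non-spare trees that are not starry.

Orient the remaining edges at the other hubs away from them, choosing arbitrarily between two such hubs. Every hub now has at least as many out-edges as its tree has edges. Each hub has at least $0.1d$ leaves, and we use some of them to cover its out-edges within $B$. All of $G[B]$ is now covered.

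\step{The grouped trees}
Partition $V\sm B$ randomly into cells of size $m$; whp they are $\sqrt\beta$-uniform. The size of a group is the number of leaves at the centres of one of its trees, divided by $d$. It lies in $[0.24,0.5]$. Assign groups to cells by Graham's rule, and define $b(x)$ and its average $\bar b$ over $V\sm B$ as before. We claim that
\begin{equation}\label{range}
\bar b=1/2\pm O(\beta),\qquad\max b-\min b\le1/2-\gamma_0.
\end{equation}
The first statement follows by counting edges. If $N\le(1+\gamma)n$, each cell gets exactly one group, which gives the second. Otherwise there are $k$ cells and at least $(1+\gamma/2)k$ groups. The $(k+1)$th largest size is then at most $1/2-\gamma/10$, as otherwise the total would be too large. The range of $b$ is at most the larger of this size and $0.26$.

Embed the cores by Lemma~\ref{latin}. Choose a random tournament on the cells. By Lemma~\ref{greedy}, embed all remaining vertices of the grouped trees except the leaves at centres, placing those of $T_w$ in out-neighbours of its cell $C_w$.

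\step{Completing $\mathcal B$}
All further vertices are placed outside $B$. First complete the subtrees from Lemma~\ref{cover}(ii) by Lemma~\ref{greedy}. By Markov's inequality there is a union $X_0$ of cells with $b\le0.6$ and $|X_0|=n/100\pm m$. Extend the trees of $\mathcal B$ greedily, one neighbour at a time, postponing the leaves at hubs.

There are at most $2\sqrt\beta n$ unplaced vertices of degree at least $\sqrt\beta n$, and we put these on distinct vertices of $X_0$. All other vertices go outside $X_0$, to vertices that have received total degree less than $\sqrt\beta n$ in this step. The former is possible because few edges into $X_0$ are ever used. For the latter, let the placed neighbour be at $x$. If $x\in B'$, its own tree excludes at most $0.5d$ neighbours of $x$, and other trees at most $0.31d$. Otherwise its own tree excludes at most $0.8d+\beta n$ neighbours, even if it is glued, and other trees at most $\eps n$. So there is always a choice.

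Finally place the leaves at hubs. This is possible because each hub has enough out-edges, and no other tree has used them.

Let $G_1$ be the graph of unused edges. Each vertex outside $B$ lies in at most $\eps n$ images of grouped trees. It is on at most $\eps n$ used edges, except that $2\sqrt\beta n$ vertices of $X_0$ may be on a further $0.3d$. It remains to assign to each centre $a$ of a grouped tree exactly $\ell(a)$ edges of $G_1$.

\step{The last edges}
For each group and each $y\in V$, independently choose an index $t$. Take $t=1$ if $y$ is in the cell of the group. Otherwise choose $t$ with probability proportional to the number of leaves at centre $t$ in a fixed member of the group.

For each ordered pair $(x,y)$ with $x\notin B$, independently choose a group in the cell of $x$, with probability proportional to its size. The pair \emph{selects} the centre of this group that is placed at $x$ and has the index chosen for $y$. This centre \emph{may take} $xy$ if $xy\in G_1$ and $y$ is not in the image of its tree. Two edges into $y$ never select the same tree. So any assignment of edges to centres that may take them keeps the embeddings injective.

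Every edge of $G_1$ may be taken by some centre. This is clear for edges meeting $B$. Between cells it follows from the tournament on the cells, and within a cell from the tournament in Lemma~\ref{latin}.

For a set $X$ of centres, let $\operatorname{av}(X)$ count the edges that some centre in $X$ may take. Let $\operatorname{fo}(X)$ count those that only centres in $X$ may take. A centre $a$ at $x$ is selected by a pair $(x,y)$, with $y$ outside its cell, with probability $\pi(a)=(1+o(1))\ell(a)/(b(x)d)$. Let $\chi(x)$ be the sum of $\pi(a)$ over the centres of $X$ at $x$, and let $s=\sum\chi(x)$. The demands $\ell(a)$ sum to $e(G_1)$. So by Hall's theorem and complementation it suffices to show
\begin{equation}\label{hall}
\operatorname{fo}(X)\le\ell(X)\le\operatorname{av}(X)\qquad\text{whenever }0<s\le(n-j)/2.
\end{equation}

Let $\hat b$ be the $\chi$-weighted average of $b$, so that $\ell(X)=(1+o(1))\hat bds$. By \eqref{range},
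\[|\hat b-\bar b|\le\Big(1-\frac s{n-j}\Big)\Big(\frac12-\gamma_0\Big),\qquad\text{so}\qquad\frac s{2n}+\frac{\gamma_0}3\le\hat b\le1-\frac s{2n}-\frac{\gamma_0}3.\]
Let $\hat b'$ be the same average after adding $0.3$ at the exceptional vertices of $X_0$. Then $\hat b'\le1-s/(2n)-\gamma_0/4$. Indeed, if $s\ge\gamma_0n$ the change is negligible, and otherwise we use $\hat b'\le\max(0.9,\max b)$.

Typicality bounds the non-trivial eigenvalues of $G$ by $\eps n$ in absolute value, so $\sum_{xy\in G}\chi(x)\chi(y)\le ps^2/2+\eps ns$. Consider the edges at which $X$ is selected. In expectation, $O(\eps ns)$ of them lie within a cell, meet $B$, or have an end at which the selected tree already contains the other end. Here we use that each image of a grouped tree has at most $\eps n$ vertices, each vertex is in at most $\eps n$ such images, and $\pi$ sums to at most $1$ on each tree. Therefore
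\[\mathbb E\operatorname{fo}(X)\le ds\Big(\frac s{2n}+O(\eps/p)\Big),\qquad\mathbb E\operatorname{av}(X)\ge ds\Big(1-(\hat b'-\hat b)-\frac s{2n}-O(\eps/p)\Big).\]
So both inequalities in \eqref{hall} hold in expectation with slack $\gamma_0ds/5$.

Both counts are sums of independent contributions of size at most $m^2$, one for each pair of cells, where we treat the vertices of $B$ as singleton cells. As $s\ge|X|/(2L^4)$, by \eqref{conc} the probability that \eqref{hall} fails for $X$ is at most $\exp(-n^{0.7}|X|)$. There are at most $n^2$ centres, so a union bound completes the proof of Theorem~\ref{stars}, and hence of Theorem~\ref{main}.\qed

\section{Concluding remarks}

For $K_{2n+1}$, the bound $n$ on the number of edges in each tree cannot be raised to $n+2$. Indeed, $2n-3$ stars with $n+2$ edges and one tree with six edges have the right total. But the stars need distinct centres, and the last tree cannot cover the $K_4$ on the other four vertices. We do not know whether $n+1$ is allowed, and we have not tried to reduce the number $18$ in Theorem~\ref{main}.

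Our argument uses the bound of half the average degree to keep the slot loads below one. It therefore does not settle the conjecture of Gy\'arf\'as~\cite{GL}, whose largest trees are spanning; see~\cite{ABCHPT,JM} for progress on that problem.

\end{document}
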